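\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\sfe}{{\sf e}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\bG}{\mathbf\Gamma}
\newcommand{\bS}{\mathbf\Sigma}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Id}{{\rm Id}}

\title{Generic regularity for the obstacle problem\\ under a lower Ricci curvature bound}
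\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We develop a regularity theory for the free boundary of the obstacle problem on $\RCD(K,N)$ spaces. The main result concerns non-collapsed spaces without boundary: for almost every solution in an increasing family, the non-regular free boundary points form a set of dimension at most $N-3$. The bound is optimal, and for $N=2$ it gives Schaeffer's conjecture on Alexandrov surfaces. On arbitrary $\RCD(K,N)$ spaces we also obtain a universal bound on the size of the free boundary, Caffarelli's dichotomy at the regular points of the space, and uniqueness of blow-ups at these points up to codimension two.
\end{abstract}

\tableofcontents

\section{Introduction}

The classical description of the free boundary in the obstacle problem is due to Caffarelli \cite{C77}, \cite{C98}. Let $\Omega\subset\R^n$ be open, $f$ a positive Lipschitz function and $u$ a solution of
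\begin{equation}\label{eq:intro}
\Delta u=f\chi_{\{u>0\}},\qquad u\geq0\qquad\text{in }\Omega.
\end{equation}
Then the points of $\Gamma(u):=\Omega\cap\partial\{u>0\}$ are of two kinds. At the \emph{regular} ones, whose set we call $\Reg(u)$, the blow-up of $u$ is a multiple of $(z_n^+)^2$ in suitable coordinates, and $\Gamma(u)$ is a hypersurface nearby. At the \emph{singular} ones the blow-up is a quadratic polynomial.

The singular set can have the same dimension as the whole free boundary, but Schaeffer \cite{Sch} conjectured that it is generically empty. For almost every member of an increasing family of solutions with $f\equiv1$, this was proved by Monneau \cite{Mon} when $n=2$. Figalli, Ros-Oton and Serra \cite{FRS} proved it for $n\leq4$, by showing that the singular set is $\cH^{n-4}$-negligible. See \cite{Kim}, \cite{Six} for the recently announced cases $n=5,6$, and \cite{BH}, \cite{FGS} for versions of Caffarelli's theory with rough coefficients.

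The obstacle problem was brought into the calculus on spaces with Ricci curvature bounded from below by Gigli and Mosconi \cite{GM}. They proved the Lewy-Stampacchia inequality on metric measure spaces, which bounds the Laplacian of the solution, and on $\RCD^*(K,N)$ spaces they showed that the solution is Lipschitz. Quadratic growth away from the contact set is discussed in an earlier version of \cite{Lin}. To our knowledge, the structure of the free boundary has not been determined in this setting.

The aim of this paper is to determine it, both for a single solution and for a generic one. The main result is that on a non-collapsed $\RCD(K,N)$ space without boundary every increasing family $(u_t)$ of solutions of \eqref{eq:intro} satisfies
\begin{equation}\label{eq:mainintro}
\dim_{\cH}\big(\Gamma(u_t)\setminus\Reg(u_t)\big)\leq N-3\qquad\text{for a.e. }t.
\end{equation}
Near its regular points, $\Gamma(u_t)$ is a bi-H\"older manifold. The number $N-3$ cannot be lowered, and for $N=2$ the set in \eqref{eq:mainintro} is empty, so that Monneau's theorem holds on every Alexandrov surface without boundary. Theorem \ref{thm:main} gives the precise statement, together with a version for collapsed spaces. It applies, for instance, to the solutions with boundary data $e^tb$, for any non-negative Sobolev function $b$.

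For a single solution on any $\RCD(K,N)$ space we prove a Minkowski content estimate whose constant depends on the space only through $K$ and $N$ (Theorem \ref{thm:mink}). At the regular points of the space we prove Caffarelli's dichotomy (Theorem \ref{thm:dich}) and, up to a set of codimension two, uniqueness of blow-ups (Theorem \ref{thm:unique}). On non-collapsed spaces without boundary the whole free boundary is then rectifiable (Corollary \ref{cor:single}).

\bigskip

The closest results on $\RCD$ spaces are those of Mondino and Semola \cite{MS} on perimeter minimizers and of Chan, Zhang and Zhu \cite{CZZ} on the one-phase problem; see also \cite{BW}. In those problems every minimizer has a singular set of codimension three. For \eqref{eq:intro} the codimension can be one, and two further dimensions must be gained from the parameter. In $\R^n$ this is done through the monotonicity formulas of Weiss, Monneau and Almgren, which come from dilations and are not available under a Ricci bound alone.

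Our proof has three ingredients. First, by Bochner's inequality $|Du_t|$ is almost subharmonic, and as a barrier it forces the free boundary to move with positive speed. Second, Bochner's inequality also shows that in harmonic coordinates the metric is H\"older continuous of order $\alpha$, in an integral sense, outside a set of dimension $N-2+\alpha$. Third, at the remaining singular points of the top stratum the solution has a quadratic expansion with error of order $2+\alpha$, with no loss in the exponent. Consequently, the time at which these points lie on the free boundary is H\"older of order $1+\alpha$. The loss and the gain balance for every $\alpha\in(0,1)$:
\[
(N-2+\alpha)-(1+\alpha)=N-3.
\]
The passage from expansions to generic regularity follows the scheme of \cite{Mon}, \cite{FRS}. As in Figalli and Serra \cite{FS}, a second blow-up leads to the thin obstacle problem, for which we use the frequency gap of Franceschini and Savin \cite{FrS}. In place of the classical monotonicity formulas we use a differential identity for the projection of $u$ on quadratic harmonic polynomials. Such projections are familiar in the Euclidean theory, see \cite{ALS}. Their advantage here is that the identity involves no derivative of the metric.

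\section{The obstacle problem on $\RCD(K,N)$ spaces}

\subsection{Preliminary notions}

Throughout, $(X,\sfd,\mm)$ is an $\RCD(K,N)$ space with $K\leq0$, $N<\infty$ and $\mm$ of full support. We refer to \cite{G15}, \cite{G18} for its calculus. The space is proper, geodesic and locally doubling, and supports a local $(1,1)$-Poincar\'e inequality \cite{Raj}. We write $|Dw|$ for the minimal weak upper gradient and $W^{1,2}_0(U)$ for the closure of $\Lip_c(U)$. Inequalities for $\Delta w$ are meant in duality with non-negative functions in $\Lip_c$, and absolutely continuous Laplacians are identified with their densities. By $\dim$ we mean Hausdorff dimension; a set of negative dimension is empty.

Let $n$ be the \textbf{essential dimension} of $X$ (\cite{MN}, \cite{BS}). We assume $n\geq2$. Fix a distance inducing pointed measured Gromov-Hausdorff convergence, and let $\sfe(x,r)$ be the distance between $(X,\sfd/r,\mm/\mm(B_r(x)),x)$ and $(\R^n,|\cdot|,\cL^n/\omega_n,0)$. The \textbf{regular set}
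\[
\cR:=\{x\in X:\ \sfe(x,r)\to0\text{ as }r\downarrow0\}
\]
has full measure. The space is \textbf{non-collapsed} if $\mm=\cH^N$, in which case $n=N$. It is then said to be \textbf{without boundary} if no tangent cone is a half-space.

\begin{theorem}[Basic facts about $\RCD$ spaces]\label{thm:facts}
Let $r\leq1$ and $B_r=B_r(x)$. The following hold, with $C=C(K,N)$.
\begin{itemize}
\item[i)] \underline{Local estimates}. Let $w\geq0$ in $B_{2r}$. If $\Delta w\geq0$, then
\[
\|w\|_{L^\infty(B_r)}+r\Big(\fint_{B_r}|Dw|^2\Big)^{1/2}\leq C\fint_{B_{2r}}w.
\]
If $\Delta w$ is bounded, then $\sup_{B_r}w\leq C(\inf_{B_r}w+r^2\|\Delta w\|_\infty)$.
\item[ii)] \underline{Lipschitz estimate}. If $\Delta w$ is bounded in $B_{2r}$, then
\[
\Lip(w|_{B_r})\leq C\Big(\frac1r\fint_{B_{2r}}|w|+r\|\Delta w\|_\infty\Big).
\]
\item[iii)] \underline{Dirichlet problem}. If $B_{2r}\neq X$, the Dirichlet problem in $B_r$ with bounded right hand side is solvable and obeys the comparison principle. Moreover, if $w\in W^{1,2}_0(B_r)$ has measure valued Laplacian in $B_r$, then $\int_{B_r}|w|\,\d\mm\leq Cr^2|\Delta w|(B_r)$.
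\item[iv)] \underline{Comparison and cut-off functions}. We have $\Delta\sfd^2(x,\cdot)\leq C$ in $B_1(x)$. For $D\subset U$ with $D$ compact and $U$ open, there is $\eta\in\Lip_c(U)$ with bounded Laplacian, $0\leq\eta\leq1$ and $\eta=1$ on $D$. For $D=\overline{B_r}$ and $U=B_{2r}$ one can have $|\Delta\eta|\leq Cr^{-2}$.
\item[v)] \underline{Bochner inequality}. If $\Delta w$ is locally Lipschitz in an open set, then there $|Dw|\in W^{1,2}_{\rm loc}$ and $\Delta|Dw|\geq K|Dw|-|D\Delta w|$. If $w$ is harmonic, then also $\Delta|Dw|^2\geq2K|Dw|^2$.
\item[vi)] \underline{Compactness}. Along a converging sequence of pointed $\RCD(K,N)$ spaces, functions which are locally bounded in $W^{1,2}$ subconverge strongly in $L^2_{\rm loc}$ to a function in $W^{1,2}_{\rm loc}$. If their Laplacians are uniformly bounded, these converge weakly to the Laplacian of the limit.
\item[vii)] \underline{Splitting maps}. Let $x\in\cR$ and $\delta>0$. For all small $r$ there is a harmonic map $h:B_r(x)\to\R^n$ whose Gram matrix $g:=(\langle\nabla h_i,\nabla h_j\rangle)_{ij}$ satisfies $\fint_{B_r(x)}|g-\Id|\leq\delta$.
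\item[viii)] \underline{Non-collapsed spaces}. If $X$ is non-collapsed, $x_j\to x\in\cR$ and $r_j\to0$, then $\sfe(x_j,r_j)\to0$. If $X$ is also without boundary, then $\dim(X\setminus\cR)\leq N-2$.
\end{itemize}
\end{theorem}

Points (i) and (iii) are standard consequences of doubling and Poincar\'e, see \cite{BB}. The last bound in (iii) is dual to the estimate $\|w\|_\infty\leq Cr^2\|\Delta w\|_\infty$ on $W^{1,2}_0(B_r)$. For (ii) see \cite{Jiang}, \cite{Kell}, and for (iv) see \cite{G15}, \cite{GM}, \cite{MN}. Point (v) follows from the Bochner inequality with Hessian term (\cite{Sav}, \cite{G18}), after localizing and applying the chain rule to $\sqrt{|Dw|^2+\eps}$. For (vi) see \cite{AH}, and for (vii) see \cite{BPS}, \cite{BNS}. Point (viii) follows from the Bishop-Gromov inequality and the volume rigidity and stratification theorems of \cite{DPG}.

We shall repeatedly use two truncation arguments.

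\begin{lemma}\label{le:trunc}
Let $U\subset\Omega\subset X$ be open and $w\in W^{1,2}_{\rm loc}(U)$.
\begin{itemize}
\item[a)] Let $w,a\geq0$ be locally bounded in $\Omega$, with $w=0$ on $\Omega\setminus U$ and $\Delta w\geq-a$ in $U$. Assume that for every $\eps>0$ we have $w\leq\eps$ in a neighborhood of $\Omega\setminus U$. Then $w\in W^{1,2}_{\rm loc}(\Omega)$ and $\Delta w\geq-a$ in $\Omega$.
\item[b)] If $\Delta w\geq c>0$ in $U$ and $(w-\eps)^+$ has compact support in $U$ for every $\eps>0$, then $w\leq0$.
\end{itemize}
\end{lemma}
\begin{proof}
In (a), Kato's inequality gives $\Delta(w-\eps)^+\geq-a$ in $U$, hence in $\Omega$. By Caccioppoli's inequality these functions are bounded in $W^{1,2}_{\rm loc}(\Omega)$, and we let $\eps\downarrow0$. In (b), testing with $(w-\eps)^+$ gives $c\int(w-\eps)^+\leq-\int|D(w-\eps)^+|^2\leq0$.
\end{proof}

We also need some Euclidean results. A \emph{global solution} is a function $U:\R^n\to\R$ with $\Delta U=\chi_{\{U>0\}}$, $0\leq U\leq C|z|^2$ and $0\in\partial\{U>0\}$. A \emph{half-space solution} is a rotation of $\frac12(z_n^+)^2$.

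\begin{theorem}[Global solutions]\label{thm:global}
Let $U$ be a global solution and $Z:=\{U=0\}$.
\begin{itemize}
\item[i)] If $\cL^n(Z)=0$, then $U=\frac12\langle Az,z\rangle$ with $A\geq0$ and $\tr A=1$.
\item[ii)] If $\cL^n(Z)>0$, then $Z$ has density $\frac12$ at $0$.
\item[iii)] If $\inf_{R>0}R^{-n}\cL^n(Z\cap B_R)>0$, then $U$ is a half-space solution.
\end{itemize}
\end{theorem}
Point (i) is Liouville's theorem. Point (ii) follows from the convexity of $U$ and the classification of blow-ups \cite{C98}. In (iii) both blow-ups and blow-downs are half-space solutions, so the monotone energy of Weiss \cite{W} is constant and $U$ is homogeneous. See also \cite{PSU}.

Put $H:=\{z_n=0\}$. A function $q\in W^{1,2}_{\rm loc}(\R^n)$ solves the \emph{thin obstacle problem} if its trace on $H$ is non-negative, $\nu:=-\Delta q$ is a non-negative measure concentrated on $H$, and the quasi-continuous representative of $q$ vanishes $\nu$-a.e.

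\begin{theorem}[A Liouville theorem for the thin obstacle problem]\label{thm:thin}
Let $q$ solve the thin obstacle problem, with $|q(z)|\leq C|z|^2\max\{1,|z|^\alpha\}$ for some $\alpha\in(0,1)$. Then $q$ is a harmonic quadratic form.
\end{theorem}
\begin{proof}
The part of $q$ which is odd in $z_n$ is harmonic, hence a quadratic form. So we can assume that $q$ is even and not zero. Its Almgren frequency is non-decreasing (\cite[Chapter 9]{PSU}) and, by the assumed bound, takes values in $[2,2+\alpha]$. The limit at infinity is the degree of a non-zero homogeneous solution. By \cite[Theorem 1]{FrS} no such degree lies in $(2,3)$. Thus the frequency is identically $2$ and $q$ is $2$-homogeneous. Such solutions are harmonic polynomials \cite{GP}.
\end{proof}

\subsection{Growth of solutions and size of the free boundary}

From now on $\Omega\subset X$ is open and $f:\Omega\to(0,\infty)$ is locally Lipschitz.

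\begin{definition}[Solutions]
A solution is a continuous function $u\in W^{1,2}_{\rm loc}(\Omega)$ such that
\begin{equation}\label{eq:sol}
u\geq0\quad\text{and}\quad0\leq\Delta u\leq f\quad\text{in }\Omega,\qquad\qquad\Delta u=f\quad\text{in }\{u>0\}.
\end{equation}
Its contact set is $\Lambda=\Lambda(u):=\{u=0\}$ and its free boundary is $\Gamma=\Gamma(u):=\Omega\cap\partial\{u>0\}$.
\end{definition}

Minimizers of $\int\frac12|Du|^2+fu\,\d\mm$ among non-negative functions with given boundary values are solutions: the two-sided bound in \eqref{eq:sol} is the Lewy-Stampacchia inequality \cite{GM}. The problem with an obstacle $\varphi$ such that $-\Delta\varphi=f$ reduces to this one by subtracting $\varphi$.

\begin{proposition}[Growth estimates]\label{prop:growth}
Let $u$ be a solution, $x\in\Gamma$ and $r\leq\frac14$. Assume that $B_{4r}(x)\subset\Omega$ and that $\kappa^{-1}\leq f\leq\kappa$ there. Then $B_{2r}(x)\neq X$ and, for positive constants depending only on $K,N,\kappa$,
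\begin{equation}\label{eq:growth}
cr^2\leq\sup_{B_r(x)}u\leq Cr^2,\qquad\Lip(u|_{B_r(x)})\leq Cr,\qquad\fint_{B_r(x)}|Du|\geq cr.
\end{equation}
Moreover, every solution satisfies $|Du|\in W^{1,2}_{\rm loc}(\Omega)$ and
\begin{equation}\label{eq:sub}
\Delta|Du|\geq K|Du|-|Df|\qquad\text{in }\Omega.
\end{equation}
\end{proposition}
\begin{proof}
The upper bounds follow from $u(x)=0$ and points (i), (ii) of Theorem \ref{thm:facts}.

Take $y\in\{u>0\}$ close to $x$ and $\rho\leq3r$. For small $c$, Laplacian comparison shows that $u-c\,\sfd^2(y,\cdot)$ has Laplacian at least $1/(2\kappa)$ in $B_\rho(y)\cap\{u>0\}$. This function is positive at $y$ and non-positive on $\Lambda$. By Lemma \ref{le:trunc}(b) there is $y'$ with $\sfd(y,y')=\rho$ and $u(y')>c\rho^2$. This proves that $B_{2r}(x)\neq X$ and gives the first lower bound.

By the Lipschitz bound, $B_{r/2}(x)$ then contains two balls of radius comparable to $r$ on which the values of $u$ differ by at least $cr^2$. The last bound in \eqref{eq:growth} follows from the Poincar\'e inequality.

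Finally, \eqref{eq:sub} holds in $\{u>0\}$ by Bochner's inequality. Since locally $|Du|\leq C\sfd(\cdot,\Lambda)$, Lemma \ref{le:trunc}(a) extends it to $\Omega$.
\end{proof}

The Euclidean versions of the next estimate go back to \cite{BK}, \cite{C81}.

\begin{theorem}[Size of the free boundary]\label{thm:mink}
Let $u$ be a solution, $x_0\in\Gamma$ and $R\leq\frac1{24}$. Assume that $B_{24R}(x_0)\subset\Omega$ and that $\kappa^{-1}\leq f\leq\kappa$, $|Df|\leq\kappa$ there. Then
\[
\mm\big(\{y\in B_R(x_0):\ \sfd(y,\Gamma)<r\}\big)\leq C(K,N,\kappa)\,\frac rR\,\mm(B_R(x_0))\qquad\forall r\in(0,R).
\]
In particular $\mm(\Gamma)=0$, the set $\Lambda$ has locally finite perimeter in $\Omega$, and \eqref{eq:sol} is equivalent to \eqref{eq:intro}.
\end{theorem}
\begin{proof}
Put $v:=|Du|$ and $\mu:=\Delta v$. In $B_{6R}(x_0)$ we have $v\leq CR$ and, by \eqref{eq:sub}, $\mu\geq-C\mm$. Integrating a cut-off function against $\mu+C\mm$ we get
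\begin{equation}\label{eq:mass}
|\mu|(B_{3R}(x_0))\leq C\,\mm(B_R(x_0))/R.
\end{equation}
Let $x\in\Gamma\cap B_{2R}(x_0)$ and let $\bar v\geq0$ be the harmonic function in $B_r(x)$ with the boundary values of $v$. Then
\[
E:=\fint_{B_r(x)}|v-\bar v|\leq Cr^2\,\frac{|\mu|(B_r(x))}{\mm(B_r(x))}.
\]
For $\theta\in(0,\frac12)$, the bounds \eqref{eq:growth} and Harnack's inequality give
\[
cr\leq\fint_{B_{r/2}(x)}\bar v+CE\leq C\fint_{B_{\theta r}(x)}\bar v+CE\leq C\theta r+C_\theta E.
\]
Choosing $\theta$ small we obtain $E\geq cr$, that is, $\mm(B_r(x))\leq Cr|\mu|(B_r(x))$.

Now take a maximal disjoint family of such balls. Their triples cover the set in the statement, and the estimate follows from \eqref{eq:mass}. The perimeter is bounded by using the functions $(1-\sfd(\cdot,\Lambda)/r)^+$. The last claim holds because $\Delta u=0$ in the interior of $\Lambda$.
\end{proof}

\subsection{Regular and singular points}

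Fix a solution $u$ and put
\[
\Theta(x,r):=\frac{\mm(\Lambda\cap B_r(x))}{\mm(B_r(x))}.
\]
The \emph{rescaling of $u$ at $(x,r)$} is the function $u/(f(x)r^2)$ on $(X,\sfd/r,\mm/\mm(B_r(x)),x)$. A \emph{blow-up} at $x$ is a limit of rescalings at $(x,r_j)$ with $r_j\to0$.

Suppose that the points $x_j\in\Gamma$ stay in a compact subset of $\Omega$ and that $r_j+\sfe(x_j,r_j)\to0$. By \eqref{eq:growth} and Theorem \ref{thm:facts}(vi), the rescalings at $(x_j,r_j)$ subconverge locally uniformly to a function $U$ on $\R^n$. This function satisfies \eqref{eq:sol} with $f\equiv1$, has quadratic growth, and has $0$ as a free boundary point. Hence it is a global solution. The Laplacians converge weakly, and so by \eqref{eq:intro} \emph{the characteristic functions of the contact sets converge weakly to $\chi_{\{U=0\}}$}.

\begin{proposition}[Thickness persists at smaller scales]\label{prop:thick}
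Let $D\subset\Omega$ be compact, $x_j\in\Gamma\cap D$ and $r_j\to0$. Assume that
\[
\sup_{s\leq r_j}\sfe(x_j,s)\to0\qquad\text{and}\qquad\inf_j\Theta(x_j,r_j)>0.
\]
If $s_j/r_j\to0$, then every limit of the rescalings at $(x_j,s_j)$ is a half-space solution.
\end{proposition}
\begin{proof}
Let $\vartheta\in(0,\frac14]$ be a lower bound for $\Theta(x_j,r_j)$. We claim that there is $\delta>0$ such that, for $x\in\Gamma\cap D$,
\[
r+\sfe(x,r)\leq\delta,\quad\Theta(x,r)\geq\vartheta\qquad\Rightarrow\qquad\Theta(x,r')\geq\tfrac14\quad\text{for some }r'\in[\delta r,r/2].
\]
Otherwise, letting $\delta\downarrow0$, we find a global solution whose contact set has positive measure and occupies at most a quarter of $B_\rho(0)$ for every $\rho\leq\frac12$. This contradicts Theorem \ref{thm:global}(ii).

For large $j$ the claim can be iterated indefinitely, starting from $(x_j,r_j)$. By doubling, $\Theta(x_j,s)\geq c>0$ for all $s\leq r_j$, with $c$ independent of $j$. Any limit of the rescalings at $(x_j,s_j)$ therefore satisfies the assumption of Theorem \ref{thm:global}(iii).
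\end{proof}

We define the \emph{regular} and the \emph{singular} points of the free boundary by
\[
\Reg(u):=\Big\{x\in\Gamma\cap\cR:\ \limsup_{r\downarrow0}\Theta(x,r)>0\Big\},\qquad\Sigma(u):=(\Gamma\cap\cR)\setminus\Reg(u).
\]

\begin{theorem}[Caffarelli's dichotomy]\label{thm:dich}
Let $u$ be a solution.
\begin{itemize}
\item[i)] If $x\in\Reg(u)$, every blow-up at $x$ is a half-space solution, and $\Theta(x,r)\to\frac12$.
\item[ii)] If $x\in\Sigma(u)$, every blow-up at $x$ has the form $\frac12\langle Az,z\rangle$ with $A\geq0$ and $\tr A=1$.
\item[iii)] If $X$ is non-collapsed, $x\in\Reg(u)$ and $\gamma\in(0,1)$, then a neighborhood of $x$ in $\Gamma$ is homeomorphic to an open subset of $\R^{N-1}$, through a map which is $\gamma$-H\"older together with its inverse.
\end{itemize}
\end{theorem}
\begin{proof}
For (i), given $s_j\to0$, choose $r_j\to0$ so slowly that $s_j/r_j\to0$, among the radii at which $\Theta(x,\cdot)$ exceeds half of its upper limit. Then apply Proposition \ref{prop:thick}. Point (ii) follows from Theorem \ref{thm:global}(i).

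For (iii), let $\Gamma\ni x_j\to x$ and $s_j\to0$, and put $r_j:=\sqrt{s_j+\sfd(x_j,x)}$. Then $\Theta(x_j,r_j)\to\frac12$. By Theorem \ref{thm:facts}(viii) and Proposition \ref{prop:thick}, the rescalings at $(x_j,s_j)$ subconverge to a half-space solution.

Their free boundaries converge, locally in the Hausdorff sense, to the corresponding hyperplane. Indeed, limits of free boundary points are free boundary points by \eqref{eq:growth}. Conversely, a point of the hyperplane is a limit of points of $\{u>0\}$ and, by the convergence of the contact sets, also of points of $\Lambda$. Geodesics joining these points meet $\Gamma$.

Since the sequences were arbitrary, for every $\eps>0$ there is $\rho>0$ such that
\[
\sfd_{GH}\big(\Gamma\cap B_s(y),B^{\R^{N-1}}_s(0)\big)\leq\eps s\qquad\forall y\in\Gamma\cap B_\rho(x),\ s\leq\rho.
\]
For $\eps=\eps(N,\gamma)$ this implies (iii), by the Reifenberg theorem for metric spaces \cite[Appendix 1]{CC}.
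\end{proof}

\section{Expansions at singular points}

\subsection{Harmonic coordinates}

Consider the balls with rational radius and center in a fixed countable dense set. For each of them and each rational $\delta>0$, choose a map as in Theorem \ref{thm:facts}(vii) if one exists. This gives a countable family $\cF$ of harmonic maps. By doubling, for $x\in\cR$, $\delta>0$ and all small $r$, some $h\in\cF$ is defined on $B_{4r}(x)$ and its Gram matrix satisfies
\begin{equation}\label{eq:split}
\fint_{B_{4r}(x)}|g-\Id|\leq\delta.
\end{equation}

\begin{definition}[$\alpha$-regular points]
For $\alpha\in(0,1)$, let $\cR_\alpha$ be the set of $x\in\cR$ for which there are $h\in\cF$, defined near $x$, and a positive definite matrix $G_x$ such that
\begin{equation}\label{eq:alpha}
\fint_{B_r(x)}|g-G_x|=O(r^\alpha)\qquad\text{as }r\downarrow0.
\end{equation}
We call $h$ an $\alpha$-chart at $x$, and put $\cR_+:=\bigcup_\alpha\cR_\alpha$.
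\end{definition}

The next proof applies the weighted maximal function argument of \cite{BPS}, \cite{BNS} to the Laplacian of the Gram matrix.

\begin{proposition}\label{prop:charts}
We have $\dim(\cR\setminus\cR_\alpha)\leq n-2+\alpha$ for every $\alpha\in(0,1)$. In particular $\dim(\cR\setminus\cR_+)\leq n-2$.
\end{proposition}
\begin{proof}
Let $x\in\cR$, let $\delta$ be small, and take $r\leq\sqrt\delta$ small and $h\in\cF$ as in \eqref{eq:split}. For a unit vector $\xi\in\R^n$, the function $w:=\langle g\xi,\xi\rangle=|D(\xi\cdot h)|^2$ satisfies $\Delta w\geq2Kw$. Integrate a cut-off function $\eta$ against the non-negative measure $\Delta w-2Kw\mm$, and use $\int\eta\,\d\Delta w=\int(w-1)\Delta\eta\,\d\mm$. By polarization, $\mu:=\sum_{i,j}|\Delta g_{ij}|$ satisfies
\begin{equation}\label{eq:bmass}
\mu(B_{2r}(x))\leq C\delta\,r^{-2}\mm(B_r(x)).
\end{equation}
Call $y\in\cR\cap B_r(x)$ \emph{good} if
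\[
s^2\mu(B_s(y))\leq\sqrt\delta\,(s/r)^\alpha\,\mm(B_s(y))\qquad\forall s\in(0,r].
\]

We claim that good points belong to $\cR_\alpha$, if $\delta$ is small in terms of $K,N,\alpha$. Let $E(s):=\inf_G\fint_{B_s(y)}|g-G|$, the infimum being over constant matrices. Compare $g$ with its harmonic replacement in $B_s(y)$. By points (iii) and (ii) of Theorem \ref{thm:facts},
\[
E(\theta s)\leq C\theta E(s)+C_\theta\sqrt\delta\,(s/r)^\alpha\qquad\forall\theta\in(0,\tfrac12).
\]
Fix $\theta$ with $C\theta\leq\frac12\theta^\alpha$. Since $E(r)\leq C\delta$, iteration gives $E(s)\leq C_\alpha\sqrt\delta\,(s/r)^\alpha$ for $s\leq r$. Summing over dyadic radii, the averages of $g$ on $B_s(y)$ converge to a matrix $G_y$ which satisfies \eqref{eq:alpha} and $|G_y-\Id|\leq C_\alpha\sqrt\delta<1$. This proves the claim.

Now fix $\eps>0$ and put $a:=n-2+\alpha+\eps$. At points of $\cR$ we have $\mm(B_{2s})/\mm(B_s)\to2^n$. Hence $\cR\setminus\cR_\alpha$ is the union over $k\in\mathbb N$ of the sets
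\[
Z_k:=\big\{y\in\cR\setminus\cR_\alpha:\ (s/s')^{n+\eps}\,\mm(B_{s'}(y))\leq k\,\mm(B_s(y))\text{ for }0<s\leq s'\leq1\big\}.
\]
No point of $Z_k\cap B_r(x)$ is good. By Vitali's lemma this set is covered by balls $B_{5s_i}(y_i)$, where $y_i\in Z_k\cap B_r(x)$ and the balls $B_{s_i}(y_i)$ are disjoint and violate the inequality defining good points. Therefore
\[
\sum_i\Big(\frac{s_i}r\Big)^a\leq Ck\sum_i\Big(\frac{s_i}r\Big)^{\alpha-2}\frac{\mm(B_{s_i}(y_i))}{\mm(B_r(x))}\leq\frac{Ck}{\sqrt\delta}\,\frac{r^2\mu(B_{2r}(x))}{\mm(B_r(x))}\stackrel{\eqref{eq:bmass}}\leq Ck\sqrt\delta.
\]
As $\delta$ is arbitrary, $\cH^a_\infty(Z_k\cap B_r(x))=o(r^a)$ at every $x\in Z_k$. The density theorem for Hausdorff content \cite[2.10.19]{Fed} gives $\cH^a(Z_k)=0$.
\end{proof}

\subsection{Uniqueness of blow-ups}

Fix $x\in\cR_\alpha$ and an $\alpha$-chart $h$ at $x$. After an affine change in $\R^n$ we can assume that $h(x)=0$ and $G_x=\Id$. Any limit of the maps $h/r$ on the rescaled spaces is Lipschitz and harmonic, hence linear. Passing to the limit in $\Delta(h_ih_j)=2g_{ij}$, we see that it is an isometry. We shall always use this limit as the coordinate $z$ on the tangent space. In particular
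\begin{equation}\label{eq:hd}
|h(y)|/\sfd(x,y)\to1\qquad\text{as }y\to x.
\end{equation}
We restrict $h$ to a small ball on which this ratio lies in $[\frac12,2]$ and $g$ is bounded. For $\zeta\in C^\infty_c(\R^n)$ and small $r$, the function $\zeta(h/r)$ then has compact support, and by the chain rule
\begin{equation}\label{eq:chain}
\big|r^2\Delta\big(\zeta(h/r)\big)-(\Delta\zeta)(h/r)\big|\leq|D^2\zeta|(h/r)\,|g-\Id|.
\end{equation}

Choose a smooth non-increasing $\psi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and put $\phi(s):=-\psi'(s)/s\geq0$. If $Q$ is a harmonic polynomial, homogeneous of degree $k$, then $\Psi(z):=Q(z)\psi(|z|)$ satisfies
\[
r\frac{\partial}{\partial r}\Big(r^{-n-k}Q(z/r)\phi(|z|/r)\Big)=r^{-n-k}(\Delta\Psi)(z/r).
\]
Indeed, with $s=|z|/r$, both sides equal $r^{-n-k}Q(z/r)\big(\psi''(s)+(n+2k-1)\psi'(s)/s\big)$. Let $v$ have bounded Laplacian near $x$, with $|v|\leq C\sfd^k(x,\cdot)$. Using \eqref{eq:chain} and \eqref{eq:alpha} and integrating by parts, we obtain
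\begin{equation}\label{eq:ode}
\begin{split}
r\frac{\d}{\d r}\Big(r^{-n-k}&\int v\,Q(h/r)\phi(|h|/r)\,\d\mm\Big)\\
&=r^{2-n-k}\int\Delta v\;Q(h/r)\psi(|h|/r)\,\d\mm+O\big(r^{\alpha-n}\mm(B_r(x))\big).
\end{split}
\end{equation}

First take $k=0$ and $v=Q=1$. The ratio between $V(r):=r^{-n}\int\phi(|h|/r)\,\d\mm$ and $r^{-n}\mm(B_r(x))$ has a positive finite limit, because $x\in\cR$. So \eqref{eq:ode} gives $|rV'|\leq Cr^\alpha V$, and $\log V$ converges as $r\downarrow0$. Multiplying $\mm$ by a constant, we can thus assume that $r^{-n}\mm$ converges to $\cL^n$ under blow-up at $x$.

Next take $k=2$. Put $T(z):=z\otimes z-\frac1n|z|^2\Id$ and
\[
M_v(r):=r^{-n-2}\int v\,T(h/r)\phi(|h|/r)\,\d\mm.
\]
The corresponding Euclidean integral recovers the traceless part of a Hessian. Namely, there is $c_0>0$ such that for every symmetric matrix $B$
\begin{equation}\label{eq:c0}
\int_{\R^n}\tfrac12\langle Bz,z\rangle\,T(z)\phi(|z|)\,\d z=c_0\Big(B-\frac{\tr B}n\Id\Big).
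\end{equation}
Let now $u$ be a solution with $x\in\Gamma$. Dividing $u$ and $f$ by $f(x)$, assume that $f(x)=1$. If $\tr B=1$ and $v=u-\frac12\langle Bh,h\rangle$, then
\begin{equation}\label{eq:e}
\Delta v=-\chi_\Lambda+e,\qquad e:=(f-1)\chi_{\{u>0\}}-\tr\big(B(g-\Id)\big),\qquad\fint_{B_r(x)}|e|=O(r^\alpha).
\end{equation}
Thus \eqref{eq:ode} becomes
\begin{equation}\label{eq:M}
rM_v'(r)=-r^{-n}\int_\Lambda T(h/r)\psi(|h|/r)\,\d\mm+O(r^\alpha).
\end{equation}

\begin{theorem}[Uniqueness of blow-ups]\label{thm:unique}
Let $u$ be a solution, $x\in\Sigma(u)\cap\cR_\alpha$ and $h$ an $\alpha$-chart at $x$. Then there is a symmetric matrix $A_x\geq0$ with $\tr(A_xG_x)=f(x)$ such that
\[
u(y)=p_x(h(y))+o(\sfd^2(x,y)),\qquad\text{where}\quad p_x(z):=\tfrac12\big\langle A_x(z-h(x)),z-h(x)\big\rangle.
\]
\end{theorem}
\begin{proof}
We use the normalizations above. Let $v:=u-\frac1{2n}|h|^2$ and $A(r):=\frac1n\Id+M_v(r)/c_0$. If the blow-up along $r_j\to0$ is $\frac12\langle Az,z\rangle$, then $A(r_j)\to A$ by \eqref{eq:c0}. By Theorem \ref{thm:dich}(ii) it follows that $|A(r)|\leq2$ for small $r$, and that
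\begin{equation}\label{eq:close}
\sup_{B_{2r}(x)}\big|u-\tfrac12\langle A(r)h,h\rangle\big|=o(r^2).
\end{equation}
It remains to prove that $A(r)$ converges. Consider the bounded function
\[
\theta(r):=r^{-n-2}\int_\Lambda|h|^2\psi(|h|/r)\,\d\mm.
\]
By \eqref{eq:M} we have $|rA'(r)|\leq C\theta(r)+Cr^\alpha$. So it suffices to show that $\theta(r)/r$ is integrable near $0$.

Fix $\delta\in(0,\frac14)$ and write $z=h/r$. By \eqref{eq:close}, $\langle A(r)z,z\rangle=o(1)$ uniformly on $\Lambda\cap\{|z|\leq1\}$. Hence, for small $r$,
\[
-\tr\big(A(r)T(z)\big)=\frac{|z|^2}n-\langle A(r)z,z\rangle\geq\frac{|z|^2}{2n}\qquad\text{on }\Lambda\cap\{\delta\leq|z|\leq1\}.
\]
On $\{|z|<\delta\}$ the left hand side is at least $-2|z|^2$, and
\[
r^{-n}\int_{\Lambda\cap\{|z|<\delta\}}|z|^2\,\d\mm\leq(2\delta)^{n+2}\theta(2\delta r).
\]
Taking the scalar product of \eqref{eq:M} with $A(r)$ we therefore get, for $r\leq r_0(\delta)$,
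\[
\frac{c_0}2\,r\frac{\d}{\d r}|A(r)|^2\geq\frac1{2n}\theta(r)-3(2\delta)^{n+2}\theta(2\delta r)-Cr^\alpha.
\]
Choose $\delta$ with $3(2\delta)^{n+2}\leq\frac1{4n}$, and integrate against $\d r/r$ on $[\rho,r_0]$. Since
\[
\int_\rho^{r_0}\theta(2\delta r)\frac{\d r}r\leq\int_\rho^{r_0}\theta(r)\frac{\d r}r+\|\theta\|_\infty\log\frac1{2\delta}
\]
and $A$ is bounded, $\int_\rho^{r_0}\theta(r)\,\d r/r$ is bounded independently of $\rho$.
\end{proof}

The rank of $A_x$ is that of the Hessian of the blow-up, and so does not depend on the chart. For $k=0,\ldots,n-1$ we put
\[
\Sigma^k(u):=\{x\in\Sigma(u)\cap\cR_+:\ \ker A_x\text{ has dimension }k\}.
\]

\subsection{The rate of convergence on the top stratum}

\begin{theorem}[Expansion of order $2+\alpha$]\label{thm:rate}
In the setting of Theorem \ref{thm:unique}, assume that $x\in\Sigma^{n-1}(u)$. Then
\[
\fint_{B_r(x)}|u-p_x\circ h|=O(r^{2+\alpha}).
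\]
\end{theorem}
\begin{proof}
We keep the same normalizations and rotate $h$ so that $p_x=\frac12z_n^2$. Put $w:=u-\frac12h_n^2$, which satisfies \eqref{eq:e} and \eqref{eq:M}.

\emph{Step 1: a sign condition.} We have $w=o(\sfd^2(x,\cdot))$. Hence $M_w(r)\to0$ and
\begin{equation}\label{eq:flat}
|h_n(y)|=o(|h(y)|)\qquad\text{as }\Lambda\ni y\to x.
\end{equation}
It follows that $-T_{nn}(h)\geq\frac1{2n}|h|^2\geq\frac1{2n}|T(h)|$ on $\Lambda$ near $x$. Integrating \eqref{eq:M} from $0$ we obtain
\begin{equation}\label{eq:sign}
|M_w(r)|\leq2n\,(M_w(r))_{nn}+Cr^\alpha\qquad\text{for small }r.
\end{equation}

\emph{Step 2: choice of scales.} The function $\sigma(r):=r^{-n-2}\int_{B_r(x)}|w|\,\d\mm$ is bounded on some interval $(0,r_0]$. Suppose by contradiction that $\sigma(r)/r^\alpha$ is unbounded. Then
\[
L_j:=\sup_{0<r\leq r_0}\frac{\sigma(r)}{\max\{r,1/j\}^\alpha}
\]
is finite and tends to $\infty$. Choose $r_j$ at which the quotient is at least $L_j/2$, and put $\sigma_j:=\sigma(r_j)$. Then $r_j^\alpha/\sigma_j\to0$, so $r_j\to0$, and
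\[
\sigma(\lambda r_j)\leq2\max\{1,\lambda^\alpha\}\,\sigma_j\qquad\forall\lambda\in(0,r_0/r_j].
\]
We now work on the spaces $(X,\sfd/r_j,\mm_j,x)$, where $\mm_j:=r_j^{-n}\mm$. Put $w_j:=w/(r_j^2\sigma_j)$ and $e_j:=e/\sigma_j$. For each $\lambda>0$ and large $j$,
\begin{equation}\label{eq:wj}
\int_{B_1}|w_j|\,\d\mm_j=1,\qquad\int_{B_\lambda}|w_j|\,\d\mm_j\leq2\lambda^{n+2}\max\{1,\lambda^\alpha\},
\end{equation}
and
\begin{equation}\label{eq:lapwj}
\Delta w_j=-\sigma_j^{-1}\chi_\Lambda+e_j,\qquad\int_{B_\lambda}|e_j|\,\d\mm_j\to0.
\end{equation}

\emph{Step 3: compactness.} Since $u\geq0$, we have $h_n\neq0$ on $\{w<0\}$. Thus $w_j=w_{j,0}-w_{j,1}-w_{j,2}$, where
\[
w_{j,0}:=w_j^+,\qquad w_{j,1}:=w_j^-\chi_{\{h_n>0\}},\qquad w_{j,2}:=w_j^-\chi_{\{h_n<0\}}
\]
are continuous and non-negative, with disjoint positivity sets. Each of them satisfies
\begin{equation}\label{eq:three}
\Delta w_{j,i}\geq-|e_j|.
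\end{equation}
On the positivity set this follows from \eqref{eq:lapwj}, using for $i=0$ that $\{w>0\}$ does not meet $\Lambda$. Lemma \ref{le:trunc}(a) then gives it everywhere.

Fix $\lambda$ and let $\xi_j\in W^{1,2}_0(B_{2\lambda})$ solve $-\Delta\xi_j=|e_j|$. By Theorem \ref{thm:facts}(iii), $\xi_j\geq0$ and $\|\xi_j\|_{L^1}\to0$. The functions $(w_{j,i}-\xi_j)^+$ are subharmonic and bounded in $L^1(B_{2\lambda})$. Hence they are bounded in $L^\infty(B_\lambda)\cap W^{1,2}(B_\lambda)$, and subconverge strongly in $L^2_{\rm loc}(B_\lambda)$. They differ from $w_{j,i}$ by at most $\xi_j$, and their pairwise products vanish.

By a diagonal argument we find non-negative functions $q_0,q_1,q_2\in W^{1,2}_{\rm loc}(\R^n)$, with vanishing pairwise products, such that $w_{j,i}\mm_j\rightharpoonup q_i\cL^n$ along a subsequence. Put $q:=q_0-q_1-q_2$, so that $|q|=q_0+q_1+q_2$. Both relations in \eqref{eq:wj} pass to $q$. In particular $q\neq0$.

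\emph{Step 4: the limit equation.} On each ball, $w_{j,i}$ is the sum of a uniformly bounded function and of one which tends to $0$ in $L^1$. Also, $g-\Id$ is bounded and tends to $0$ in $L^1$. So \eqref{eq:chain} gives
\[
\int w_{j,i}\,\Delta\big(\zeta(h/r_j)\big)\,\d\mm_j\to\int_{\R^n}q_i\,\Delta\zeta\,\d z\qquad\forall\zeta\in C^\infty_c(\R^n).
\]
By \eqref{eq:three} each $q_i$ is subharmonic, and then \eqref{eq:wj} yields $|q|\leq C|z|^2\max\{1,|z|^\alpha\}$. By \eqref{eq:lapwj}, $\nu:=-\Delta q$ is a non-negative measure. It is concentrated on $H$: if the support of $\zeta$ misses $H$, then by \eqref{eq:flat} $\zeta(h/r_j)$ vanishes on $\Lambda$ for large $j$.

Each of the Sobolev functions $q_1,q_2$ vanishes on one side of $H$, and so has zero trace on $H$. Thus $q=q_0\geq0$ on $H$. Finally, for $0\leq\zeta\in C^\infty_c(\R^n)$, locality of the gradient and subharmonicity of $q_0$ give
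\[
0\leq\int\zeta q_0\,\d\nu=\int\nabla q\cdot\nabla(\zeta q_0)\,\d z=\int\nabla q_0\cdot\nabla(\zeta q_0)\,\d z\leq0.
\]
Hence $q$ solves the thin obstacle problem.

\emph{Step 5: conclusion.} By Theorem \ref{thm:thin}, $q=\frac12\langle Bz,z\rangle$ with $\tr B=0$. As $q\geq0$ on $H$, we have $B_{nn}\leq0$. On the other hand, $M_w(r_j)/\sigma_j\to c_0B$ by \eqref{eq:c0}. Dividing \eqref{eq:sign} by $\sigma_j$ we get $|B|\leq2nB_{nn}\leq0$. So $q=0$, a contradiction.
\end{proof}

\section{Generic regularity}

\subsection{The speed of the free boundary}

\begin{definition}[Increasing families]
Let $I\subset\R$ be an interval. A family $(u_t)_{t\in I}$ of solutions in $\Omega$, with the same $f$, is called increasing if $t\mapsto e^{-t}u_t(x)$ is non-decreasing for every $x\in\Omega$.
\end{definition}

The basic example is the following. Let $\Omega$ be bounded with $\mm(X\setminus\Omega)>0$, let $f$ be bounded and let $0\leq b\in W^{1,2}(X)$. Take as $u_t$ the minimizer with boundary values $e^tb$. Then $v_t:=e^{-t}u_t$ is the unique minimizer of
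\[
E_t(v):=\int_\Omega\tfrac12|Dv|^2+e^{-t}fv\,\d\mm
\]
among non-negative functions with boundary values $b$. For $t<s$, the submodularity of the Dirichlet energy (as in \cite{GM}) gives $E_t(v_t\land v_s)+E_s(v_t\lor v_s)\leq E_t(v_t)+E_s(v_s)$. By uniqueness $v_t\leq v_s$.

From now on $(u_t)$ is an increasing family, and we put
\[
\bG:=\bigcup_t\Gamma(u_t),\qquad\bS:=\bigcup_t\Sigma(u_t),\qquad\bS^k:=\bigcup_t\Sigma^k(u_t).
\]

\begin{proposition}[Positive speed]\label{prop:speed}
For compact sets $D\subset\Omega$ and $J\subset I$ there are $c,C>0$ such that, for all $t<s$ in $J$,
\begin{equation}\label{eq:speed}
u_s-u_t\geq c\,(s-t)|Du_t|\qquad\mm\text{-a.e. on }D,
\end{equation}
and
\begin{equation}\label{eq:liptau}
s-t\leq C\sfd(x,y)\qquad\forall x\in\Gamma(u_t)\cap D,\ y\in\Gamma(u_s)\cap D.
\end{equation}
\end{proposition}
\begin{proof}
Take an open set $U$ with $D\subset U\Subset\Omega$, and a cut-off function $\eta$ as in Theorem \ref{thm:facts}(iv). Since $0\leq u_t\leq u_{\max J}$, there is $L$ such that $|Du_t|\leq L$ on $U$ for all $t\in J$. The function
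\[
v:=\big(|Du_t|-L(1-\eta)\big)^+
\]
has compact support in $U$ and equals $|Du_t|$ on $D$. By \eqref{eq:sub} and Kato's inequality, $\Delta v\geq-C$ in $U$, with $C$ independent of $t$. Choose $c>0$ with $cC<\inf_Uf$ and put
\[
w:=(s-t)(cv+u_t)-(u_s-u_t).
\]
In $U\cap\{u_t>0\}$ the function $u_s-u_t$ is harmonic, so that $\Delta w\geq(s-t)(\inf_Uf-cC)>0$ there.

Moreover $u_s\geq e^{s-t}u_t\geq(1+s-t)u_t$, whence $w\leq c(s-t)v$. Since $v\leq|Du_t|\leq C\sfd(\cdot,\Lambda(u_t))$ near $\Lambda(u_t)$, each $(w-\eps)^+$ has compact support in $U\cap\{u_t>0\}$. By Lemma \ref{le:trunc}(b), $w\leq0$. This proves \eqref{eq:speed}.

For \eqref{eq:liptau} we can assume that $\sfd(x,y)$ is small. Let $r>\sfd(x,y)$ be small, and apply \eqref{eq:speed} on a compact neighborhood of $D$. By \eqref{eq:growth}, used at $x$ for $u_t$ and at $y$ for $u_s$,
\[
c(s-t)r\leq\fint_{B_r(x)}(u_s-u_t)\leq\sup_{B_{2r}(y)}u_s\leq Cr^2.
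\]
We conclude by letting $r\downarrow\sfd(x,y)$.
\end{proof}

In particular the free boundaries are disjoint. We define $\tau:\bG\to I$ by $\tau:=t$ on $\Gamma(u_t)$. By \eqref{eq:liptau}, $\bG$ is a countable union of sets on which $\tau$ is Lipschitz.

\subsection{The union of the singular sets}

\begin{proposition}[Rectifiability of the strata]\label{prop:strata}
For each $k$, the set $\bS^k$ is covered by countably many Lipschitz images of subsets of $\R^k$.
\end{proposition}
\begin{proof}
Let $x\in\bS^k$ and let $h\in\cF$ be a chart at $x$. By Theorem \ref{thm:unique} and \eqref{eq:hd}, as $y\to x$ in $\Lambda(u_{\tau(x)})$ the vectors $(h(y)-h(x))/\sfd(x,y)$ can accumulate only at non-zero elements of $\ker A_x$. Choose a rational matrix $\pi:\R^n\to\R^k$ which is injective on $\ker A_x$. Then, for some $j\in\mathbb N$,
\begin{equation}\label{eq:cone}
\sfd(x,y)\leq j\,|\pi h(y)-\pi h(x)|\qquad\forall y\in\Lambda(u_{\tau(x)})\cap B_{1/j}(x).
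\end{equation}
Divide $\bS^k$ into countably many sets, each having common $h,\pi,j$ and diameter less than $1/j$. Let $x,y$ lie in one of them, labeled so that $\tau(x)\leq\tau(y)$. Then $y\in\Lambda(u_{\tau(y)})\subset\Lambda(u_{\tau(x)})$, and \eqref{eq:cone} applies. Thus on each set $\pi\circ h$ has a Lipschitz inverse.
\end{proof}

The interval $I$ may be a single point. We can therefore complete the description of an individual solution.

\begin{corollary}[Structure of a single free boundary]\label{cor:single}
Let $X$ be non-collapsed and without boundary, and let $u$ be a solution. Then $\Gamma(u)$ has locally finite $\cH^{N-1}$ measure and is countably $\cH^{N-1}$-rectifiable. Outside a subset of dimension at most $N-2$ the blow-up is unique up to isometry, and is either a half-space solution or a quadratic form on $\R^N$.
\end{corollary}
\begin{proof}
Locally $\mm(B_r)\geq cr^N$, so the measure bound follows from Theorem \ref{thm:mink}. By Theorem \ref{thm:facts}(viii) and Proposition \ref{prop:charts} we have $\dim(X\setminus\cR_+)\leq N-2$. On $\cR_+$, Theorems \ref{thm:dich} and \ref{thm:unique} describe the blow-ups, and Proposition \ref{prop:strata} gives the rectifiability of the singular points. The set $\Reg(u)$ lies in the essential boundary of $\Lambda$, which has locally finite perimeter. This boundary is $\cH^{N-1}$-rectifiable by \cite{ABS}, \cite{BPS}.
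\end{proof}

On the top stratum, $\tau$ is much flatter than \eqref{eq:liptau} indicates.

\begin{proposition}[Flatness of $\tau$ on the top stratum]\label{prop:holder}
For each $\alpha\in(0,1)$, the set $\bS^{n-1}\cap\cR_\alpha$ is a countable union of sets on each of which, for some constant $C$,
\[
|\tau(x)-\tau(y)|\leq C\sfd^{1+\alpha}(x,y).
\]
\end{proposition}
\begin{proof}
By Theorem \ref{thm:rate} it suffices to consider a subset $S$ with the following properties. The map $\tau$ takes $S$ into a compact subset of $I$; a fixed $h\in\cF$ is an $\alpha$-chart at all points of $S$; and for a fixed $j$
\begin{equation}\label{eq:unif}
\fint_{B_r(y)}\Big(|g-G_y|+r^{-2}|u_{\tau(y)}-p_y\circ h|\Big)\leq jr^\alpha\qquad\forall y\in S,\ r\leq1/j.
\end{equation}
We claim that for each $x\in S$ there is $m\in\mathbb N$ such that
\begin{equation}\label{eq:oneside}
\tau(y)-\tau(x)\leq m\,\sfd^{1+\alpha}(x,y)\qquad\forall y\in S\cap B_{1/m}(x).
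\end{equation}
The statement then follows by dividing $S$ into sets with common $m$ and diameter less than $1/m$.

Fix $x\in S$ and normalize $h$ so that $h(x)=0$ and $G_x=\Id$. Constants may now depend on $x$. Let $y\in S$ be close to $x$, with $\tau(y)>\tau(x)$, and put
\[
r:=\sfd(x,y),\qquad w:=u_{\tau(y)}-u_{\tau(x)}\geq0,\qquad P_y(z):=r^{-2}(p_y-p_x)(rz).
\]
Applying \eqref{eq:unif} on $B_{2r}(x)$ and on $B_{3r}(y)$ we get $|G_y-\Id|\leq Cr^\alpha$ and
\begin{equation}\label{eq:wP}
\fint_{B_{2r}(x)}\big|r^{-2}w-P_y(h/r)\big|\leq Cr^\alpha.
\end{equation}
Recall that $A_y\geq0$ and $\tr(A_yG_y)=f(y)$. Hence $|A_y|\leq C$ and $|\tr A_y-\tr A_x|\leq Cr^\alpha$. The polynomial $P_y$, of degree at most two, thus satisfies
\[
|\Delta P_y|\leq Cr^\alpha,\qquad\fint_{B_{2r}(x)}P_y^-(h/r)\leq Cr^\alpha,\qquad P_y(h(y)/r)=-r^{-2}p_x(h(y))\leq0.
\]

These imply $\|P_y\|\leq Cr^\alpha$ for $y$ near $x$, in any fixed norm on such polynomials. Otherwise, along a sequence $y\to x$, the polynomials $P_y/\|P_y\|$ would converge to a non-zero harmonic polynomial which is non-negative on $B_2(0)$ and, by \eqref{eq:hd}, vanishes at a point of the unit sphere. This contradicts the strong maximum principle.

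Now \eqref{eq:speed}, \eqref{eq:growth} and \eqref{eq:wP} give
\[
c\,(\tau(y)-\tau(x))\,r\leq\fint_{B_{2r}(x)}w\leq Cr^{2+\alpha},
\]
which is \eqref{eq:oneside}.
\end{proof}

\subsection{The main theorem}

We use a standard variant of Eilenberg's inequality; compare \cite[Section 7]{FRS}.

\begin{lemma}\label{le:eil}
Let $E\subset\bG$ satisfy $\dim E\leq a$, where $a\geq0$. Assume that $E$ is a countable union of sets on each of which $|\tau(x)-\tau(y)|\leq C\sfd^p(x,y)$, with $p>0$ fixed. Then $\dim(E\cap\Gamma(u_t))\leq a-p$ for a.e.\ $t$.
\end{lemma}
\begin{proof}
We can assume that the inequality holds on all of $E$. If $a<p$, then $\cL^1(\tau(E))\leq C\cH^p(E)=0$. Otherwise let $a'>a$. For each $m$ cover $E$ by subsets $E_{m,i}$ of diameters $d_{m,i}$ such that $\sum_id_{m,i}^{a'}\leq2^{-m}$. The set $\tau(E_{m,i})$ lies in an interval $J_{m,i}$ of length at most $Cd_{m,i}^p$, so
\[
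\int_\R\sum_m\sum_id_{m,i}^{a'-p}\chi_{J_{m,i}}(t)\,\d t<\infty.
\]
For a.e.\ $t$ the inner sum tends to $0$ as $m\to\infty$, and therefore $\cH^{a'-p}(E\cap\Gamma(u_t))=0$. Let $a'\downarrow a$ along a sequence.
\end{proof}

\begin{theorem}[Generic regularity of the free boundary]\label{thm:main}
Let $(X,\sfd,\mm)$ be an $\RCD(K,N)$ space of essential dimension $n\geq2$, let $\Omega\subset X$ be open and $f:\Omega\to(0,\infty)$ locally Lipschitz, and let $(u_t)_{t\in I}$ be an increasing family of solutions of \eqref{eq:intro}. Then the following hold for a.e.\ $t\in I$.
\begin{itemize}
\item[i)] $\dim\Sigma(u_t)\leq n-3$.
\item[ii)] If $X$ is non-collapsed and without boundary, then
\[
\dim\big(\Gamma(u_t)\setminus\Reg(u_t)\big)\leq N-3.
\]
For every $\gamma\in(0,1)$, outside a relatively closed set of dimension at most $N-3$, the free boundary $\Gamma(u_t)$ is an $(N-1)$-dimensional manifold with $\gamma$-bi-H\"older charts.
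\end{itemize}
In dimension two the exceptional sets are empty.
\end{theorem}
\begin{proof}
Fix an integer $m\geq2$ and put $\alpha_i:=i/m$. The set $\bS$ is covered by the sets in the table below. For each of them we list a bound $a$ for the dimension, from Proposition \ref{prop:charts} or \ref{prop:strata}, and an exponent $p$ admissible in Lemma \ref{le:eil}, from Proposition \ref{prop:speed} or \ref{prop:holder}.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|c|c}
\text{set}&a&p\\ \hline
\bS\setminus\cR_{\alpha_1}&n-2+\alpha_1&1\\
\bS^0\cup\cdots\cup\bS^{n-2}&n-2&1\\
(\bS^{n-1}\cap\cR_{\alpha_i})\setminus\cR_{\alpha_{i+1}},\quad1\leq i\leq m-2&n-2+\alpha_{i+1}&1+\alpha_i\\
\bS^{n-1}\cap\cR_{\alpha_{m-1}}&n-1&1+\alpha_{m-1}
\end{array}
\]
In every row $a-p\leq n-3+\frac1m$. By Lemma \ref{le:eil}, $\dim\Sigma(u_t)\leq n-3+\frac1m$ for a.e.\ $t$. Letting $m\to\infty$ proves (i).

In case (ii) we have $\dim(\bG\setminus\cR)\leq N-2$. Lemma \ref{le:eil} with $p=1$ gives $\dim(\Gamma(u_t)\setminus\cR)\leq N-3$ for a.e.\ $t$, and together with (i) this proves the dimension bound. The points of $\Gamma(u_t)$ near which a $\gamma$-bi-H\"older chart exists form a relatively open set. By Theorem \ref{thm:dich}(iii) this set contains $\Reg(u_t)$.
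\end{proof}

We close with some comments on the statement.
\begin{itemize}
\item[i)] The bound on $\Gamma(u_t)\setminus\Reg(u_t)$ is optimal for every $N\geq3$. Let $Y$ be a two-dimensional flat cone with vertex $o$ and total angle less than $2\pi$. The product $X:=\R^{N-2}\times Y$ is a non-collapsed $\RCD(0,N)$ space without boundary. On $\Omega:=\{|z_1|<1\}$ the functions
\[
u_t:=\tfrac12\big((z_1+t)^+\big)^2,\qquad|t|<1,
\]
solve \eqref{eq:intro} with $f\equiv1$ and satisfy $\partial_tu_t\geq u_t$. For every $t$ we have $\Gamma(u_t)\setminus\Reg(u_t)=\{-t\}\times\R^{N-3}\times\{o\}$. Thus the Euclidean bound of \cite{FRS} does not extend to this class.

In this example the non-regular points come from the singularities of $X$. We do not know whether $n-3$ is optimal for $\Sigma(u_t)$ alone.

\item[ii)] Exceptional parameters cannot be avoided. On the unit ball of $\R^N$, the family with boundary values $\frac12e^tz_N^2$ and $f\equiv1$ has $u_0=\frac12z_N^2$, whose free boundary is entirely singular.

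\item[iii)] The manifold statement fails on collapsed spaces. By \cite{HNW} there is an $\RCD$ space $Y$ none of whose non-empty open subsets is a manifold, and the free boundaries of $\frac12((z+t)^+)^2$ on $\R\times Y$ are copies of $Y$.
\end{itemize}

\end{document}
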